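\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\CAT}{\operatorname{CAT}(0)}
\newcommand{\Hm}{\mathcal{H}^1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\title{Rectifiability of 1-dimensional measures with density ratio below $6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a measure on a Euclidean, Hilbert or $\CAT$ space is $1$-rectifiable if, almost everywhere, its upper $1$-density is less than $6/5$ times its lower $1$-density. This improves the constant $1.01$ of Morse and Randolph (1944) and Moore (1950). We also show that the optimal constant is less than $2$ in the plane and at most $\sqrt3$ in Hilbert space.
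\end{abstract}
\maketitle

\section{Introduction}

A basic theme of geometric measure theory is that the geometry of a measure is encoded in the mass it gives to small balls. For a Borel measure $\mu$ on a metric space $(X,d)$, the \emph{lower} and \emph{upper densities} at $x\in X$ are
\[
\Theta_*(\mu,x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{2r},\qquad
\Theta^*(\mu,x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{2r}.
\]
We call $\mu$ \emph{rectifiable} if it is concentrated on countably many Lipschitz images of subsets of $\mathbb R$, and \emph{purely unrectifiable} if it vanishes on each such image. When this notation and terminology is applied to a set $E\subset X$, it refers to the restriction $\Hm\llcorner E$ of $1$-dimensional Hausdorff measure.

This paper is about how far apart the two densities of an unrectifiable measure must be. Besicovitch \cite{besi} showed that a planar set of finite length is rectifiable if its two densities agree almost everywhere. For general measures, Morse and Randolph \cite{MR} in the plane and Moore \cite{moore} in $\mathbb R^n$ showed that the condition
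\begin{equation}\label{ratio}
0<\Theta^*(\mu,x)<c\,\Theta_*(\mu,x)<\infty\qquad\text{for $\mu$-a.e. }x
\end{equation}
implies rectifiability when $c=1.01$. Preiss \cite{preiss} later proved the corresponding statement for $m$-dimensional densities, with a non-explicit constant depending on $m$ and $n$.

Write $c(X)$ for the supremum of those $c$ for which \eqref{ratio} implies rectifiability in $X$. Finding the optimal constants in these theorems is an open problem, see De Lellis \cite[Chapter 10]{delellis}. To our knowledge, the bounds available so far are
\[
1.01\le c(\mathbb R^n)\le 2\qquad(n\ge2).
\]
The upper bound comes from Besicovitch's purely unrectifiable set of lower density $1/2$, see \cite{besi,dickinson}. We improve both bounds. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a complete separable $\CAT$ space, for example $\mathbb R^n$ or $\ell^2$, and let $\mu$ be a Borel measure on $X$ that is finite on bounded sets. If
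\[
0<\Theta^*(\mu,x)<\tfrac65\,\Theta_*(\mu,x)<\infty\qquad\text{for $\mu$-a.e. }x,
\]
then $\mu$ is rectifiable.
\end{theorem}

Wang and Zhao \cite{WZ} recently proved Besicovitch's $1/2$-conjecture: a set of finite length in a Hilbert space is rectifiable if its lower density exceeds $1/2$ almost everywhere. The upper density of such a set is at most $1$, so the analogue for measures would be $c(\mathbb R^n)=2$. This is false.

\begin{theorem}\label{examples}
We have $c(\mathbb R^2)\le1.96$, $c(\ell^2)\le\sqrt3$, and $c(\mathbb R^n)\le\sqrt3/(1-2^{1-n})$ for every $n\ge2$.
\end{theorem}

In particular, the best constant that works in every dimension lies between $6/5$ and $\sqrt3$. We do not determine it, and we have no reason to believe that either bound is sharp.

Some hypothesis on $X$ is needed in Theorem \ref{main}. Indeed, $\ell^1$ contains a purely unrectifiable set whose upper and lower densities both equal $1/2$, see Preiss and Ti\v{s}er \cite{PT} and Bate \cite{bate1reg}. Most of our argument is valid in any metric space, where it shows that this example is extremal among sets of small density ratio.

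\begin{theorem}\label{metric}
Let $X$ be a complete metric space and let $E\subset X$ be a Borel set with $\Hm(E)<\infty$. If
\[
\Theta_*(E,x)>\tfrac12\quad\text{and}\quad\Theta^*(E,x)<\tfrac65\,\Theta_*(E,x)
\]
for $\Hm$-a.e.\ $x\in E$, then $E$ is rectifiable.
\end{theorem}

We now describe the proofs of Theorems \ref{main} and \ref{metric}. By a criterion of Bate and Valentine \cite{BV}, it is enough to show that tangent spaces are connected. Every tangent is a metric measure space $(Y,d,\nu)$ with
\[
r\le\nu(B(y,r))\le Cr\qquad\text{for all }y\in Y,\ r>0,
\]
where $C<6/5$. Suppose that $Y$ splits into two closed sets, and that $p$ and $q$ realise the distance between them. Then the open balls of radius $d(p,q)$ about $p$ and $q$ are disjoint, and together they use up most of the mass allowed in the ball of twice the radius. This observation goes back to Besicovitch's circle pairs \cite{besi}, and versions of it appear in \cite{MR,PT,bate1reg,BV}.

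There are two further steps. The first is to find a piece of $Y$ that is well isolated. A compact open subset of $Y$ has measure at least its distance to the rest of the space, and we choose one for which the quotient of these two quantities is nearly minimal. Such a set has no large internal gaps. In Proposition \ref{isolated} we combine this with the observation above to show that the quotient is less than $5/4$.

The second step uses the geometry of $X$. The lower mass bound inside a well isolated set controls its moment of inertia. In Proposition \ref{smallball} we deduce that the set fits inside a ball, centred at one of its own points, that is too small to hold its measure.

We finish by mentioning some related work. The case $C=1$ is understood completely: Bate \cite{bate1reg} classified these spaces, and the analysis of gaps in that paper is the closest precursor of our first step. Without a hypothesis on the upper density, Preiss and Ti\v{s}er \cite{PT} proved that lower density above $(2+\sqrt{46})/12$ implies rectifiability in any metric space. For improvements of this bound see De Lellis, Glaudo, Massaccesi and Vittone \cite{DGMV} and the account in \cite{WZ}.

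The paper is organised as follows. In \S\ref{prelims} we collect the results that we use and derive the mass bounds for tangents. The two steps above are carried out in \S\ref{clusters} and \S\ref{curvature}. Theorems \ref{main} and \ref{metric} are proved in \S\ref{results}, and Theorem \ref{examples} in \S\ref{upper}.

\section{Preliminaries}\label{prelims}

In this section $(X,d)$ is a complete separable metric space. All measures are Borel and finite on bounded sets. We write $B(x,r)$ for closed balls and $U(x,r)$ for open balls.

\subsection{Density and differentiation}

We use the following standard facts.

\begin{theorem}\label{standard}
Let $\mu$ be a measure on $X$, let $A\subset X$ be Borel and let $t>0$.
\begin{enumerate}
\item If $\Theta^*(\mu,\cdot)\ge t$ on $A$, then $\mu(A)\ge t\,\Hm(A)$. If $\Theta^*(\mu,\cdot)\le t$ on $A$, then $\mu(A)\le2t\,\Hm(A)$.
\item Suppose that $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ for $\mu$-a.e.\ $x$. Then, for each bounded Borel function $h$ and $\mu$-a.e.\ $x$, the $\mu$-average of $h$ over $B(x,r)$ tends to $h(x)$ as $r\to0$.
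\item Suppose that $\Hm(A)<\infty$ and $b>1$. Then for $\Hm$-a.e.\ $x\in A$ there is an $r_0>0$ such that $\Hm(A\cap S)\le b\diam S$ whenever $x\in S$ and $\diam S<r_0$.
\end{enumerate}
\end{theorem}

These can be found in \cite[2.10.19]{federer}, \cite[Section 3.4]{HKST} and \cite[2.10.18]{federer} respectively. Note that (2) applies to every measure satisfying \eqref{ratio}.

\begin{lemma}\label{reduction}
Suppose that $\mu$ satisfies \eqref{ratio}. Then $\mu$-almost all of $X$ is covered by countably many Borel sets $E$ such that $\Hm(E)<\infty$, $\mu\llcorner E\ll\Hm$, and $\Hm\llcorner E$ satisfies \eqref{ratio} with the same $c$.
\end{lemma}

\begin{proof}
Fix $x_0\in X$. For $j\in\mathbb N$, let $E$ be the set of $x\in B(x_0,j)$ with $1/j\le\Theta^*(\mu,x)\le j$. These Borel sets cover $\mu$-almost all of $X$. By Theorem \ref{standard}(1), applied to the Borel subsets of $E$, we have $\Hm\llcorner E=h\mu$, where $1/(2j)\le h\le j$ on $E$ and $h=0$ elsewhere. By Theorem \ref{standard}(2), at almost every $x\in E$ the two densities of $\Hm\llcorner E$ are those of $\mu$ multiplied by $h(x)$.
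\end{proof}

\subsection{Regular spaces}

\begin{definition}
Let $C\ge1$. A \emph{$C$-regular space} $(Y,d,\nu)$ is a nonempty complete metric space with a Borel measure $\nu$ such that
\[
r\le\nu(B(y,r))\le Cr\qquad\text{for all }y\in Y,\ r>0.
\]
\end{definition}

In such a space, open balls also satisfy $\nu(U(y,r))\ge r$. The space is unbounded. Its closed balls are compact, since a ball can contain only boundedly many disjoint balls of a given radius. Multiplying $d$ and $\nu$ by the same positive number preserves $C$-regularity, and we call this \emph{rescaling}.

\subsection{Tangents of metric measure spaces}

We use the tangents of Bate \cite{bate}, which adapt those of Preiss \cite{preiss} to metric spaces. We need only the following description of them. If $(Y,\nu,y_0)$ is a tangent of $\mu$ at $x\in\supp\mu$, then there are radii $r_i\to0$, a complete separable pointed metric space $(Z,z)$, and pointed isometric embeddings of $(Y,y_0)$ and of each $(\supp\mu,d/r_i,x)$ into $(Z,z)$, under which
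\[
\frac{\mu}{\mu(B(x,r_i))}\longrightarrow\nu
\]
weakly, against bounded continuous functions with bounded support. If $\nu_i\to\nu$ in this sense, then for bounded open $U$ and bounded closed $F$,
\begin{equation}\label{weak}
\nu(U)\le\liminf_{i}\nu_i(U),\qquad\nu(F)\ge\limsup_i\nu_i(F).
\end{equation}

\begin{theorem}[Bate and Valentine {\cite[Theorem 1.1]{BV}}]\label{criterion}
Let $E\subset X$ be $\Hm$-measurable with $\Hm(E)<\infty$. Suppose that, for $\Hm$-a.e.\ $x\in E$, we have $\Theta_*(E,x)>0$ and every tangent of $\Hm\llcorner E$ at $x$ has connected support. Then $E$ is rectifiable.
\end{theorem}

The next lemma is a routine blow-up argument. We give the proof because the exact constants matter.

\begin{lemma}\label{tangents}
Let $E\subset X$ be Borel with $\Hm(E)<\infty$, and suppose that $\lambda=\Hm\llcorner E$ satisfies \eqref{ratio} with $c=6/5$. For $\lambda$-a.e.\ $x$, every tangent $\nu$ of $\lambda$ at $x$ has the following properties after multiplication by a positive constant, where $Y=\supp\nu$.
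\begin{enumerate}
\item $(Y,d,\nu)$ is $C$-regular for some $C<6/5$.
\item If $\Theta_*(E,x)>1/2$, then there is a $\kappa<1$ such that $\nu(K)\le\kappa\diam K$ for all nonempty compact $K\subset Y$.
\item If $X$ is $\CAT$, then $Y$ embeds isometrically into a complete $\CAT$ space.
\end{enumerate}
\end{lemma}

\begin{proof}
For rational $a,r_0>0$, $b>1$ and $C\in(1,6/5)$, let $G$ be the set of $x\in E$ such that
\begin{align*}
ar\le\lambda(B(x,r))&\le Car&&\text{for all }0<r<r_0,\\
\lambda(S)&\le b\diam S&&\text{for all Borel }S\ni x\text{ with }\diam S<r_0.
\end{align*}
By hypothesis and Theorem \ref{standard}(3), almost every $x$ lies in one of these countably many sets. If $\Theta_*(E,x)>1/2$, we may choose this set so that $b<a$. By Theorem \ref{standard}(2), we may also assume that $x$ is a $\lambda$-density point of the closure $\overline G$.

Let $\nu$ be a tangent at $x$, with $r_i$ and $Z$ as above. For large $i$, the numbers $\lambda(B(x,r_i))/(ar_i)$ lie in $[1,C]$. So, after passing to a subsequence and multiplying $\nu$ by a constant, the images $\nu_i$ of $\lambda/(ar_i)$ in $Z$ converge weakly to $\nu$. By \eqref{weak}, $\nu(B(z,1))\ge1$, so $Y$ is nonempty. Let $G_i$ be the image of $G$ under the $i$-th embedding.

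Fix $y\in Y$ and $\eta>0$. By \eqref{weak}, $\liminf_i\nu_i(U(y,\eta))>0$. On the other hand, $\nu_i(U(y,\eta)\setminus\overline{G_i})\to0$, because $x$ is a density point of $\overline G$. Hence $U(y,\eta)$ meets $G_i$ for all large $i$. As $\eta$ is arbitrary, there are $y_i\in G_i$ with $y_i\to y$. For all $r,\eta>0$, \eqref{weak} now gives
\begin{gather*}
\nu(B(y,r+\eta))\ge\limsup_i\nu_i(B(y_i,r))\ge r,\\
\nu(U(y,r+\eta))\le\liminf_i\nu_i(B(y_i,r+2\eta))\le C(r+2\eta).
\end{gather*}
Letting $\eta\to0$ proves (1).

For (2), let $N$ be the open $\eta$-neighbourhood of $K$ in $Z$. It meets $G_i$ for large $i$, and so $\nu_i(N)\le(b/a)(\diam K+2\eta)$ for large $i$. By \eqref{weak}, (2) holds with $\kappa=b/a$.

For (3), view each $y_i$ as a point of $X$. Then $y\mapsto(y_i)_i$ is an isometric embedding of $Y$ into an ultralimit of the spaces $(X,d/r_i,x)$. This ultralimit is a complete $\CAT$ space by \cite[I.5.53 and II.3.10]{BH}.
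\end{proof}

\subsection{Barycentres}

We will use curvature only through the following inequality. In a Hilbert space it is an identity, and $o$ is the usual centre of mass.

\begin{theorem}[{\cite[Propositions 4.3 and 4.4]{sturm}}]\label{variance}
Let $\pi$ be a compactly supported probability measure on a complete $\CAT$ space $W$. There is a point $o\in W$, the barycentre of $\pi$, such that
\[
d(y,o)^2\le\int\big(d(y,z)^2-d(o,z)^2\big)\,d\pi(z)\qquad\text{for all }y\in W.
\]
\end{theorem}

\section{Clusters in Disconnected Regular Spaces}\label{clusters}

In this section we show that a disconnected $C$-regular space with $C<6/5$ contains a compact set whose distance to the rest of the space is almost as large as its measure. No curvature assumption is needed.

\begin{definition}[Cluster]
A \emph{cluster} in a $C$-regular space $(Y,d,\nu)$ is a nonempty set $K\subset Y$ that is compact and open. Its \emph{gap} is $\gap(K)=\dist(K,Y\setminus K)$.
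\end{definition}

Since $Y$ is unbounded and closed balls are compact, the gap is positive, finite and attained. By definition,
\begin{equation}\label{inside}
U(y,r)\subset K\qquad\text{for all }y\in K\text{ and }r\le\gap(K).
\end{equation}
In particular, $\gap(K)\le\nu(K)$.

\begin{lemma}\label{exists}
Every disconnected $C$-regular space with $C<6/5$ contains a cluster.
\end{lemma}

\begin{proof}
Let $Y$ be the disjoint union of nonempty closed sets $Y_1$ and $Y_2$. Their distance may be zero, so we begin by finding a pair that is almost closest in its own neighbourhood. We claim that there are $p\in Y_1$ and $q\in Y_2$ such that
\begin{equation}\label{almost}
d(p',q')\ge0.99\,d(p,q)\qquad\text{for all }p'\in Y_1\cap B(p,3d(p,q)),\ q'\in Y_2.
\end{equation}
If not, there are $p_k\in Y_1$ and $q_k\in Y_2$ with
\[
d(p_{k+1},q_{k+1})<0.99\,d(p_k,q_k)\quad\text{and}\quad d(p_k,p_{k+1})\le3d(p_k,q_k)
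\]
for all $k$. These sequences are Cauchy and have a common limit in $Y_1\cap Y_2$, which is impossible.

Rescale so that $d(p,q)=1$, and suppose that some $y\in Y_1$ has $d(p,y)=3/2$. By \eqref{almost}, the balls $U(p,0.99)$ and $U(y,1/2)$ lie in $Y_1$, and $U(q,0.99)$ lies in $Y_2$. These three balls are therefore pairwise disjoint subsets of $B(p,2)$. This gives $2.48\le2C$, a contradiction. Hence $Y_1\cap B(p,3/2)=Y_1\cap U(p,3/2)$, and this set is a cluster.
\end{proof}

The gap of this cluster may be very small compared with its measure. We therefore replace it by one that is nearly optimal.

\begin{lemma}\label{select}
Suppose that a $C$-regular space contains a cluster. Then it contains a cluster $K$ such that, for every partition of $K$ into nonempty compact sets $K_1$ and $K_2$,
\begin{equation}\label{nosplit}
\dist(K_1,K_2)<\tfrac35\gap(K).
\end{equation}
\end{lemma}

\begin{proof}
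Let $\theta\in(0,1]$ be the supremum of $\gap(K)/\nu(K)$ over all clusters, and choose $K$ with $\gap(K)/\nu(K)>5\theta/6$. Suppose that a partition violates \eqref{nosplit}, labelled so that $\nu(K_1)\le\nu(K)/2$. Then $K_1$ is a cluster with $\gap(K_1)\ge\frac35\gap(K)$. Thus
\[
\frac{\gap(K_1)}{\nu(K_1)}\ge\frac65\cdot\frac{\gap(K)}{\nu(K)}>\theta,
\]
contrary to the definition of $\theta$.
\end{proof}

\begin{prop}\label{isolated}
Every disconnected $C$-regular space with $C<6/5$ contains a cluster $K$ such that
\[
\diam K\le\nu(K)<\tfrac54\gap(K).
\]
\end{prop}

\begin{proof}
Let $K$ be given by Lemmas \ref{exists} and \ref{select}, and rescale so that $\gap(K)=1$. Choose $p\in K$ and $q\notin K$ with $d(p,q)=1$, and set
\[
f(r)=\nu(K\cap B(p,r)).
\]
For $1\le r\le2$, the ball $U(q,r-1)$ lies in $B(p,r)\setminus K$. Therefore
\begin{equation}\label{budget}
f(r)\le Cr-(r-1)<1+\frac r5\qquad\text{for }1\le r\le2.
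\end{equation}
We will compare this with lower bounds obtained by placing disjoint balls in $K$. Each of these balls has its centre in $K$ and radius at most $1$, and so lies in $K$ by \eqref{inside}.

\emph{Step 1: no point of $K$ has distance from $p$ in $[4/3,8/5]$.}
Let $y\in K$ and $t=d(p,y)$. If $4/3\le t\le3/2$, then $U(p,1)$ and $U(y,t-1)$ are disjoint subsets of $B(p,2t-1)$. By \eqref{budget},
\[
t\le f(2t-1)<1+\frac{2t-1}5,
\]
which forces $t<4/3$. If $3/2\le t\le8/5$, then $U(p,1)$ and $U(y,2-t)$ are disjoint subsets of $B(p,2)$. Hence $3-t\le f(2)<7/5$, which forces $t>8/5$. Both cases are contradictory.

It follows that $K$ is the disjoint union of the compact sets
\[
K_1=K\cap B(p,4/3)\quad\text{and}\quad K_2=K\setminus U(p,8/5).
\]
Let $u$ be the least number with $u\ge1$ and $K_1\subset B(p,u)$. Then $u<4/3$ and $\nu(K_1)=f(u)$.

\emph{Step 2: $u\le\nu(K_1)<5/4$.}
If $u=1$, the first inequality holds because $U(p,1)\subset K_1$. If $u>1$, choose $y\in K_1$ with $d(p,y)=u$ and let $s=\min\{u-1,\,8/5-u\}$. The ball $U(y,s)$ is disjoint from $U(p,1)$ and lies in $K\cap U(p,8/5)=K_1$. Thus
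\[
1+s\le f(u)<1+\frac u5.
\]
Since $u<4/3$, we have $8/5-u>u/5>s$. Hence $s=u-1$, and again $u\le f(u)$. In either case $u\le f(u)<1+u/5$. This gives $u<5/4$, and then $f(u)<5/4$.

\emph{Step 3: $K_2$ is empty.}
Suppose not. Let $z$ be a point of $K_2$ closest to $p$, and put $v=d(p,z)>8/5$. By \eqref{nosplit},
\[
v-u\le\dist(K_1,K_2)<\frac35.
\]
In particular $v<2$. Let $s=\min\{v-u,\,2-v\}>0$. The ball $U(z,s)$ lies in $B(p,2)$ and is disjoint from $K_1$. By Step 2,
\[
f(2)\ge u+s=\min\{v,\,2-(v-u)\}>\frac75,
\]
which contradicts \eqref{budget}.

Hence $K=K_1$ and $\nu(K)<5/4$. Finally, take two points of $K$ at distance $D=\diam K$. The open balls of radius $\min\{D/2,1\}$ about them are disjoint subsets of $K$, so $\min\{D,2\}\le\nu(K)$. As $\nu(K)<2$, this gives $D\le\nu(K)$.
\end{proof}

\section{Clusters in Non-positive Curvature}\label{curvature}

Clusters as in Proposition \ref{isolated} do occur in $\ell^1$, even when $C=1$. We now show that they are incompatible with non-positive curvature.

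\begin{prop}\label{smallball}
Let $(Y,d,\nu)$ be a $C$-regular space contained in a complete $\CAT$ space, and let $K\subset Y$ be a cluster with $\nu(K)\le\frac54\gap(K)$. Then there is an $x\in K$ such that
\[
K\subset B\big(x,\tfrac45\nu(K)\big).
\]
In particular, $C\ge5/4$.
\end{prop}

\begin{proof}
Rescale so that $\nu(K)=1$, and hence $\gap(K)\ge4/5$. Let $o$ be the barycentre of $\nu\llcorner K$, which need not belong to $Y$. Let $x$ be a point of $K$ nearest to $o$ and $y$ a point of $K$ farthest from $o$, and write
\[
t=d(o,x),\qquad R=d(o,y).
\]
Then $K\subset B(x,R+t)$, so it suffices to prove that $R+t\le4/5$.

We first split $\nu\llcorner K$ into the four fifths closest to $y$ and a remainder. By \eqref{inside},
\[
\rho:=\inf\{r:\nu(K\cap B(y,r))\ge4/5\}\le4/5.
\]
Let $\omega$ be the measure of total mass $4/5$ obtained by adding to $\nu\llcorner U(y,\rho)$ a suitable fraction of the restriction of $\nu$ to $\{z\in K:d(y,z)=\rho\}$. Then $\omega'=\nu\llcorner K-\omega$ is a nonnegative measure of mass $1/5$.

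The measure $\omega$ is concentrated on $K\cap B(y,4/5)$, and $\omega(B(y,r))\ge r$ for $0<r\le4/5$. Therefore
\[
\int d(y,z)^2\,d\omega(z)\le\int_0^{4/5}2r\Big(\frac45-r\Big)\,dr=\frac{64}{375}.
\]
Since $d(o,z)\ge t$ on $K$, it follows that
\begin{equation}\label{near}
\int\big(d(y,z)^2-d(o,z)^2\big)\,d\omega(z)\le\frac{64}{375}-\frac45t^2.
\end{equation}
For each $z\in K$, the triangle inequality gives
\[
d(y,z)^2-d(o,z)^2\le R^2+2R\,d(o,z)\le3R^2,
\]
and so
\begin{equation}\label{far}
\int\big(d(y,z)^2-d(o,z)^2\big)\,d\omega'(z)\le\frac35R^2.
\end{equation}
By Theorem \ref{variance}, the left hand sides of \eqref{near} and \eqref{far} add up to at least $R^2$. Hence
\[
\frac25R^2+\frac45t^2\le\frac{64}{375}.
\]
By the Cauchy--Schwarz inequality,
\[
(R+t)^2\le\Big(\frac52+\frac54\Big)\cdot\frac{64}{375}=\frac{16}{25},
\]
as required. The last assertion follows from $1=\nu(K)\le\nu(B(x,4/5))\le4C/5$.
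\end{proof}

Propositions \ref{isolated} and \ref{smallball} together give the following.

\begin{corollary}\label{connected}
If $C<6/5$, then every $C$-regular space that embeds isometrically into a complete $\CAT$ space is connected.
\end{corollary}

\section{Small Density Ratio Implies Rectifiable}\label{results}

We can now prove the two rectifiability theorems.

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be one of the sets given by Lemma \ref{reduction} with $c=6/5$. By Lemma \ref{tangents}(1) and (3) and Corollary \ref{connected}, for $\Hm$-a.e.\ $x\in E$ every tangent of $\Hm\llcorner E$ at $x$ has connected support. By Theorem \ref{criterion}, $E$ is rectifiable. Since $\mu\llcorner E\ll\Hm$, the measure $\mu\llcorner E$ is rectifiable too. Countably many such sets cover $\mu$-almost all of $X$, so $\mu$ is rectifiable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
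A set of finite $\Hm$ measure is separable, so after replacing $X$ by the closure of $E$ we may assume that $X$ is separable. By Theorem \ref{standard}(3), $\Theta^*(E,x)\le1$ almost everywhere on $E$. Thus $\Hm\llcorner E$ satisfies \eqref{ratio} with $c=6/5$.

Let $x$ be a point with $\Theta_*(E,x)>1/2$ at which Lemma \ref{tangents} holds, and let $(Y,d,\nu)$ be a tangent at $x$, normalised as in that lemma. If $Y$ were disconnected, Proposition \ref{isolated} and Lemma \ref{tangents}(2) would give a cluster $K$ with
\[
0<\nu(K)\le\kappa\diam K\le\kappa\,\nu(K),
\]
where $\kappa<1$. Hence $Y$ is connected, and Theorem \ref{criterion} shows that $E$ is rectifiable.
\end{proof}

\section{Unrectifiable Measures with Density Ratio Below Two}\label{upper}

The measures in this section are Euclidean versions of the example in $\ell^1$ from \cite{PT,bate1reg}. Let $\mathbb P$ be the fair coin-tossing measure on the set $\Omega$ of sequences $\alpha=(\alpha_k)_{k\ge0}$ with entries in $\{0,1\}$. Let $e_0,e_1,\dots$ be the standard basis of $\ell^2$. For $n\ge2$ define
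\[
\Phi_\infty(\alpha)=\sum_{k\ge0}\alpha_k2^{-k}e_k\in\ell^2,\qquad
\Phi_n(\alpha)=\sum_{k\ge0}\alpha_k2^{-k}e_{k\bmod n}\in\mathbb R^n.
\]
For $2\le n\le\infty$, let $\mu_n$ be the pushforward of $\mathbb P$ under $\Phi_n$. Its support is $\Phi_n(\Omega)$.

We first compare these maps. For finite $n$ and $\alpha,\beta\in\Omega$,
\begin{equation}\label{compare}
|\Phi_n(\alpha)-\Phi_n(\beta)|\ge(1-2^{1-n})\,|\Phi_\infty(\alpha)-\Phi_\infty(\beta)|.
\end{equation}
Indeed, put $\eta=1/(2^n-1)$. Consider a residue class modulo $n$ on which $\alpha$ and $\beta$ differ, and let $k$ be the first index in this class where they do. The corresponding coordinate of $\Phi_n(\alpha)-\Phi_n(\beta)$ has modulus at least $2^{-k}(1-\eta)$. The part of $\Phi_\infty(\alpha)-\Phi_\infty(\beta)$ indexed by this class has norm at most $2^{-k}(1+\eta)$. Since $(1-\eta)/(1+\eta)=1-2^{1-n}$, summing squares over the classes gives \eqref{compare}.

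\begin{lemma}\label{lowerbound}
For $2\le n\le\infty$, the measure $\mu_n$ is purely unrectifiable, and $\mu_n(B(x,r))\ge r/2$ for all $x\in\supp\mu_n$ and $0<r\le2$.
\end{lemma}

\begin{proof}
We have $|\Phi_n(\alpha)-\Phi_n(\beta)|\le\sum_k|\alpha_k-\beta_k|2^{-k}$. For fixed $\alpha$ and random $\beta$, the right hand side is uniformly distributed on $[0,2]$. This gives the lower bound.

By the same inequality and \eqref{compare}, $\Phi_n$ is bi-Lipschitz for the ultrametric $2^{-\min\{k:\,\alpha_k\ne\beta_k\}}$ on $\Omega$. In particular $\mu_n\ll\Hm$. If $\mu_n$ were not purely unrectifiable, its support would therefore contain a bi-Lipschitz image of a set $A\subset\mathbb R$ of positive Lebesgue measure \cite[Lemma 4]{kirchheim}. Near a density point, $A$ contains finite chains whose steps are arbitrarily small compared with the distance between their endpoints. Such a set has no bi-Lipschitz embedding into an ultrametric space.
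\end{proof}

\begin{lemma}\label{hilbert}
For all $x\in\supp\mu_\infty$ and $r>0$, we have $\mu_\infty(B(x,r))\le\sqrt3\,r/2$.
\end{lemma}

\begin{proof}
The measure of the ball does not depend on $x$, and equals
\[
F(r)=\mathbb P\Big(\sum_{k\ge0}\alpha_k4^{-k}\le r^2\Big).
\]
Conditioning on $\alpha_0$ shows that $F(r)=F(2r)/2$ for $r<1$. Hence $m:=\sup_{r>0}F(r)/r$ is the supremum over $r\ge1$, and $1/2\le m\le1$. For $r=\sqrt{1+s^2}$ with $s\ge0$, the same conditioning gives $F(r)\le\frac12+\frac12F(2s)$, and so
\[
\frac{F(r)}r\le\frac{\min\{1,\frac12+ms\}}{\sqrt{1+s^2}}.
\]
The function $(\frac12+ms)/\sqrt{1+s^2}$ increases on $[0,2m]$, and $1/(2m)\le2m$. Thus the right hand side is largest at $s=1/(2m)$. We obtain $m\le(1+1/(4m^2))^{-1/2}$, that is, $m^2\le3/4$.
\end{proof}

\begin{lemma}\label{plane}
For all $x\in\supp\mu_2$ and $r>0$, we have $\mu_2(B(x,r))\le0.98\,r$.
\end{lemma}

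\begin{proof}
The digit $\alpha_0$ divides the support into two halves at distance $2/3$. Each half is a copy of the whole, with distances and measure multiplied by $1/2$. If $r<2/3$, then $B(x,r)$ meets only one half. Using this repeatedly, we may assume that $r\ge2/3$.

Changing all the even digits, or all the odd digits, is a reflection that preserves $\mu_2$. So we may assume that $x=\Phi_2(\alpha)$ with $\alpha_0=\alpha_1=0$, and then $x\in[0,\frac13]\times[0,\frac16]$. For $y=\Phi_2(\beta)$ with $\beta_0=1$, this gives
\[
|x-y|^2\ge\Big(\frac23+\frac{\beta_2}4\Big)^2+\beta_1\Big(\frac13+\frac{\beta_3}8\Big)^2.
\]
We divide these points $y$ into six groups, where $*$ denotes either digit. The running total includes the mass $1/2$ of the half containing $x$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
(\beta_2,\beta_1,\beta_3)&\text{mass}&\text{running total}&|x-y|\text{ is at least}\\ \hline
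(0,0,*)&1/8&5/8&0.66\\
(0,1,0)&1/16&11/16&0.74\\
(0,1,1)&1/16&3/4&0.80\\
(1,0,*)&1/8&7/8&0.91\\
(1,1,0)&1/16&15/16&0.97\\
(1,1,1)&1/16&1&1.024
\end{array}
\]
The measure of $B(x,r)$ is at most the running total in the last row whose final entry does not exceed $r$. In every row, the running total is less than $0.98$ times the final entry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
By Lemma \ref{lowerbound}, each $\mu_n$ is purely unrectifiable and has lower density at least $1/4$ on its support. By Lemmas \ref{plane} and \ref{hilbert}, the ratio $\Theta^*/\Theta_*$ is at most $1.96$ for $\mu_2$ and at most $\sqrt3$ for $\mu_\infty$. By \eqref{compare} and Lemma \ref{hilbert}, it is at most $\sqrt3/(1-2^{1-n})$ for $\mu_n$. Each of these measures therefore satisfies \eqref{ratio} for every $c$ larger than the stated bound.
\end{proof}

\end{document}
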